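# Flow by powers of the Gauss curvature in Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be a compact Riemannian manifold with strictly convex boundary, and let α > 0. We prove that the $K^\alpha$-flow contracts ∂Ω to a point if and only if Ω carries a strictly convex function. In that case the point is round for every α > 1/(n+2), and ellipsoidal for α = 1/(n+2). We obtain convergence rates, and for α > 3/(n+2) we compute the leading deviation from a sphere in terms of the ambient Ricci tensor. The results apply to every strictly convex domain in a Cartan–Hadamard manifold or in a manifold of nonnegative sectional curvature, with no pinching assumption.

## 1. Introduction

Throughout, Ω is a smooth compact connected Riemannian manifold of dimension n+1 ≥ 2. Its boundary M is nonempty and *strictly convex*, meaning that its principal curvatures with respect to the outer normal ν are positive. For α > 0, let $M_t=X(M,t)$, $0\le t<T$, be the maximal smooth strictly convex solution of
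$$\partial_tX=-K^\alpha\nu,\qquad M_0=\partial\Omega, \tag{1.1}$$
where $K=\kappa_1\cdots\kappa_n$ is the product of the principal curvatures. A smooth function is *strictly convex* if its Hessian is positive definite.

### Previous results

In $\mathbb R^{n+1}$ the flow contracts to a point, by Tso [T] and Chow [C]. Andrews, Guan and Ni [AGN], extending [GN], proved that for α > 1/(n+2) the rescaled flow converges smoothly to a self-similar solution. Brendle, Choi and Daskalopoulos [BCD] showed that this limit is a sphere; see [A03] for n = 1. For α = 1/(n+2) the limit is an ellipsoid [A96].

The best extension to curved spaces that I know of is due to Chen and Huang [CH]. In the sphere and in hyperbolic space they prove contraction to a point for α > 0, and roundness for α > 1/(n+2). Their proof uses a chart that sends geodesics to straight lines, and such charts exist only in constant curvature. Recent work treats free boundaries [LWZ] and the $\sigma_k$-flow [LWZZ], both in Euclidean space.

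In variable curvature, contraction theorems are known for curve shortening [Gr] and for other speeds. Huisken [Hu] treated mean curvature flow when the initial hypersurface is sufficiently convex relative to the ambient curvature and its derivative. Andrews [A94] treated speeds such as the harmonic mean curvature, assuming $\sec\ge-k^2$ and $\kappa_i>k$. For Cartan–Hadamard manifolds, Ghomi and Spruck [GS] and, in 2026, Hong [Ho] describe the harmonic mean curvature flow as the only flow known to preserve convexity while contracting a hypersurface to a point.

### New results

**Theorem A.** *For every α > 0 the following are equivalent.*

1. *Ω carries a strictly convex function.*
2. *T < ∞, and the regions enclosed by $M_t$ shrink to a point p as t → T.*

*If these hold, the principal curvatures have a positive lower bound on $M\times[0,T)$.*

Put
$$\mu=1+n\alpha,\qquad \gamma=(n+2)\alpha-1,\qquad r(t)=\big(\mu(T-t)\big)^{1/\mu}.$$

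**Theorem B.** *Suppose that Ω carries a strictly convex function and that α ≥ 1/(n+2). For t near T we can write $M_t=\{\exp_p(\rho(\xi,t)\xi):\xi\in\mathbb S^n\subset T_p\Omega\}$, and the following hold in every $C^k(\mathbb S^n)$.*

*(i) If α > 1/(n+2), then ρ/r → 1. More precisely, $\rho/r-1$ is $O(r^\gamma)$ if γ < 2, and $O(r^2|\log r|)$ if γ = 2. If γ > 2, then*
$$\frac\rho r=1+\frac{\alpha r^2}{3}\left(\frac{\mathrm{Ric}^\circ_p(\xi,\xi)}{(n+2)\alpha-3}-\frac{\mathrm{Scal}(p)}{(n+1)(n\alpha+3)}\right)+o(r^2), \tag{1.2}$$
*where $\mathrm{Ric}^\circ$ is the trace-free Ricci tensor.*

*(ii) If α = 1/(n+2), then $r^{-1}\exp_p^{-1}(M_t)$ converges to an ellipsoid that is centred at the origin and encloses the volume of the unit ball.*

**Corollary C.** *The flow contracts to a point for all α > 0, and the conclusions of Theorem B hold for α ≥ 1/(n+2), in each of the following cases.*

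- *Ω is a domain in a Cartan–Hadamard manifold.*
- *Ω has nonnegative sectional curvature.*
- *Ω has $\sec\ge-k^2$, and ∂Ω has $\kappa_i>k\tanh(k\ell)$, where $\ell=\max_\Omega\operatorname{dist}(\cdot,\partial\Omega)$.*

In the first case the squared distance from a point is strictly convex. In the other two, a strictly convex function exists by [PSUZ, Lemma 2.1]. (Orientability, assumed there, can be removed by averaging on the orientation cover.)

Thus the convergence theorem of [AGN], in its strengthened forms [BCD, CH], extends to arbitrary ambient metrics under a hypothesis that is also necessary. The hypothesis is not automatic: it fails whenever Ω contains a closed geodesic. No claim is made about the limiting shape for α < 1/(n+2).

### Method

The main difficulty is to preserve convexity. In variable curvature ∇h is not symmetric, and the evolution of $\log\kappa_1$ contains errors of size $\kappa_1^{-1}\kappa_2^{-2}$. A convex function, used as a barrier as in [Ge], absorbs only errors of size $\kappa_1^{-1}$.

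The new observation concerns the product $\kappa_1\cdots\kappa_m$ of the m smallest curvatures. For this product the worst errors cancel, and those that remain have size $\kappa_1^{-1}(1+\kappa_{m+1}^{-2})$. We can therefore bound $\kappa_n,\kappa_{n-1},\dots,\kappa_1$ from below, in that order.

For the asymptotics we use the entropy of [GN, AGN], together with the idea from [CH] of correcting it by a decaying term. The critical exponent needs a separate iteration. The Euclidean results that we quote are stated as (F1)–(F5).

## 2. Preservation of uniform convexity

Let h be the second fundamental form, with eigenvalues $\kappa_1\le\dots\le\kappa_n$ and trace H. Put $b=h^{-1}$, $b_k=1/\kappa_k$ and $F=K^\alpha$. The connections of $M_t$ and Ω are ∇ and $\bar\nabla$. Define
$$\mathcal L=\frac1{\alpha F}\,\partial_t-b^{kl}\nabla_k\nabla_l .$$
If a function attains its minimum over $M\times[t_1,t_2]$ at a time later than $t_1$, then $\mathcal L$ of it is nonpositive there. For f > 0,
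$$\mathcal L\log f=\mathcal Lf/f+b^{kl}\nabla_k\log f\,\nabla_l\log f. \tag{2.1}$$
Constants c, C > 0 may depend on Ω and α, but not on t.

The shape operator W satisfies the standard equation
$$\partial_tW=\nabla^2F+F(W^2+\mathcal R), \tag{2.2}$$
where $\mathcal R(e,e)$ is the ambient sectional curvature of e∧ν for a unit tangent vector e. Hence
$$\mathcal LF=F\,(H+b^{kl}\mathcal R_{kl}). \tag{2.3}$$

By the Codazzi equation, $\Xi_{jkl}:=\nabla_jh_{kl}-\nabla_kh_{jl}$ equals, up to sign, the ambient curvature component $\bar R(e_j,e_k,e_l,\nu)$. Differentiating this in the direction $e_k$ produces $\bar\nabla\bar R$ and products of $\bar R$ with $h(e_k,\cdot)$. So, in a principal frame,
$$|\Xi|\le C,\qquad|\nabla_k\Xi|\le C(1+\kappa_k). \tag{2.4}$$

**Lemma 2.1.** *Let 1 ≤ m ≤ n and $P_m=\log(\kappa_1\cdots\kappa_m)$. Near any point $(x_0,t_0)$ there is a smooth function $P\ge P_m$, equal to $P_m$ at that point, such that at that point*
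$$\mathcal LP\ \ge\ \sum_{i\le m<a\le n}(\kappa_a-\kappa_i)-C\,(1+b_{m+1}^2)\operatorname{tr}b. \tag{2.5}$$
*Here $b_{n+1}=0$, and C depends only on n, α and bounds for $|\bar R|$ and $|\bar\nabla\bar R|$.*

*Proof.* We use indices i, j ≤ m and a, c > m, while k, l range over 1,…,n.

Take an ordered principal frame at $(x_0,t_0)$. Extend it by parallel transport along the geodesics of $M_{t_0}$ from $x_0$, and then smoothly in time as an orthonormal frame. Let $D=(h(e_a,e_c))_{a,c>m}$ and
$$P=\log K-\log\det D,$$
with det D = 1 if m = n. By eigenvalue interlacing, $\det D\le\kappa_{m+1}\cdots\kappa_n$. So $P\ge P_m$, with equality at $(x_0,t_0)$.

We compute at that point. The motion of the frame changes the matrix of W by a commutator with W, whose diagonal vanishes. By (2.2),
$$\frac{b_k}{\alpha F}\,\partial_t\big(h(e_k,e_k)\big)=b_k\nabla_k\nabla_k\log K+E_k,$$
where
$$E_k=b_k\Big(\alpha(\nabla_k\log K)^2+\frac{\kappa_k^2+\mathcal R_{kk}}\alpha\Big)\ge-Cb_k .$$
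In particular $\mathcal L\log K=\sum_kE_k$. Differentiating log det twice gives
$$\nabla_a\nabla_a\log K=\sum_kb_k\nabla_a\nabla_ah_{kk}-\sum_{k,l}b_kb_l(\nabla_ah_{kl})^2,$$
$$\nabla_k\nabla_k\log\det D=\sum_ab_a\nabla_k\nabla_kh_{aa}-\sum_{a,c}b_ab_c(\nabla_kh_{ac})^2.$$
Therefore $\mathcal LP=\sum_iE_i+S_1+S_2$, where
$$S_1=\sum_{a,k}b_ab_k\big(\nabla_k\nabla_kh_{aa}-\nabla_a\nabla_ah_{kk}\big),$$
$$S_2=\sum_{a,k,l}b_ab_kb_l(\nabla_ah_{kl})^2-\sum_{k,a,c}b_kb_ab_c(\nabla_kh_{ac})^2.$$

In $S_1$ the terms with k > m cancel by antisymmetry. For k = i ≤ m, the Ricci identity and the Gauss equation give
$$\begin{aligned}\nabla_i\nabla_ih_{aa}-\nabla_a\nabla_ah_{ii}&=(\nabla_i\nabla_a-\nabla_a\nabla_i)h_{ia}+\nabla_i\Xi_{iaa}-\nabla_a\Xi_{aii}\\&=\big(\kappa_i\kappa_a+\overline{\sec}(e_i,e_a)\big)(\kappa_a-\kappa_i)+\nabla_i\Xi_{iaa}-\nabla_a\Xi_{aii}.\end{aligned}$$
By (2.4) and $\kappa_i\le\kappa_a$, this is at least $\kappa_i\kappa_a(\kappa_a-\kappa_i)-C(1+\kappa_a)$. Hence
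$$S_1\ge\sum_{i,a}(\kappa_a-\kappa_i)-C(1+b_{m+1})\operatorname{tr}b.$$

In $S_2$ the terms with all three indices greater than m cancel. What remains is
$$S_2=\sum_{a,i,j}b_ab_ib_j(\nabla_ah_{ij})^2+\sum_{i,a,c}b_ib_ab_c\big(2(\nabla_ah_{ic})^2-(\nabla_ih_{ac})^2\big).$$
Since $(\nabla_ih_{ac})^2\le2(\nabla_ah_{ic})^2+2\Xi_{iac}^2$, we get $S_2\ge-Cb_{m+1}^2\operatorname{tr}b$. Adding the estimates for $E_i$, $S_1$ and $S_2$ proves (2.5). ∎

**Lemma 2.2.** *The map $X:M\times[0,T)\to\Omega$ is an injective local diffeomorphism. Thus $M_t$ bounds the compact connected domain $\Omega_t=\Omega\setminus X(M\times[0,t))$, and these domains are strictly nested.*

*Proof.* Regard Ω as a domain in a slightly larger manifold. Since F > 0, the map X is a local diffeomorphism, and for a short time it parametrizes a collar of ∂Ω.

Suppose $t_1<T$ is the first time at which $X|_{M\times[0,t_1]}$ is not injective. Then $M_{t_1}\subset\Omega_t$ for all $t<t_1$, so $M_{t_1}$ misses every earlier hypersurface. Hence two sheets of $M_{t_1}$ meet at some point q.

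Choose a unit vector e at q that has nonnegative inner product with both outer normals. By strict convexity, $\exp_q(\sigma e)$ lies strictly on the outer side of both sheets for small σ > 0. Both sheets therefore passed through this point before time $t_1$, which is a contradiction.

Finally, $\Omega_t$ is connected because it is Ω with a collar removed. ∎

**Proposition 2.3.** *If Ω carries a strictly convex function, then $\kappa_1\ge c_0>0$ on $M\times[0,T)$.*

*Proof.* Scale the function φ so that $\bar\nabla^2\phi\ge\bar g$. On $M_t$ we have $\nabla^2\phi=\bar\nabla^2\phi-(\partial_\nu\phi)h$ and $\partial_t\phi=-F\partial_\nu\phi$. Hence
$$\mathcal L\phi=(n-1/\alpha)\,\partial_\nu\phi-b^{kl}\bar\nabla^2_{kl}\phi\le C-\operatorname{tr}b.$$

We show by descending induction on m that $b_m$ is bounded, starting from $b_{n+1}=0$. Suppose that $b_{m+1}$ is bounded. Then (2.5) gives $\mathcal LP\ge-C_m\operatorname{tr}b$. Put $A=C_m+1$.

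Fix $t_2<T$, and consider a minimum point of $P_m-A\phi$ on $M\times[0,t_2]$. If it occurs at a positive time, then $P-A\phi$ also has a local minimum there, so
$$0\ge\mathcal L(P-A\phi)\ge\operatorname{tr}b-CA.$$
At that point *all* principal curvatures are therefore at least 1/(CA), and $P_m\ge-m\log(CA)$. If the minimum occurs at time 0, it is controlled by the initial data.

Since φ is bounded, $P_m$ has a lower bound independent of $t_2$. As $\kappa_m\ge e^{P_m/m}$, the induction is complete. ∎

## 3. Proof of Theorem A

Assume first that Ω carries a strictly convex function. Put $\Omega_T=\bigcap_{t<T}\Omega_t$. This is a nonempty compact connected subset of the interior of Ω.

The arrival time, equal to t on $M_t$, has gradient of length $1/F\le c_0^{-n\alpha}$. Hence $T\le c_0^{-n\alpha}\operatorname{diam}\Omega<\infty$. We extend the arrival time continuously by the value T on $\Omega_T$.

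**Lemma 3.1.** *Every $q\in\Omega_T$ is the centre of a normal coordinate ball $U_q$ such that the following holds for all t ≤ T. The set $\Omega_t\cap U_q$ is convex in the Euclidean sense. If it contains x and y, then $\Omega_t$ contains the Euclidean ball of radius $c|x-y|^2$ about (x+y)/2.*

*Proof.* A curve in Ω with geodesic curvature less than $c_0$ and endpoints in $\Omega_t$ stays in $\Omega_t$. Otherwise, at a minimum of the arrival time along the curve, it would touch some $M_{t'}$ from inside, and its curvature there would be at least $c_0$.

In normal coordinates the metric is $\delta+O(|x|^2)$ and the Christoffel symbols are $O(|x|)$. If $U_q$ is small, the previous statement therefore applies to all curves in $2U_q$ with Euclidean curvature at most $c_0/2$. For small c these include
$$\sigma\mapsto\tfrac12(x+y)+\tfrac\sigma2(y-x)+(1-\sigma^2)z,\qquad|\sigma|\le1,$$
whenever $|z|\le c|x-y|^2$. Taking z = 0 gives convexity, and taking σ = 0 gives the ball. ∎

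The next lemma adapts Tso's estimate [T].

**Lemma 3.2.** *Fix $t_1<T$ and a smooth vector field Z near $\Omega_{t_1}$. Let $w=\langle Z,\nu\rangle$. For $t\ge t_1$,*
$$|\mathcal LF-HF|\le CF,\qquad|\mathcal Lw-Hw|\le C. \tag{3.1}$$
*If 0 < δ ≤ 1 and w ≥ 2δ on $M\times[t_1,t_2]$, then $F\le C\delta^{-\mu}w$ there. The constant C does not depend on δ or $t_2$.*

*Proof.* Since tr b is bounded, (2.3) gives the first inequality. Using $\partial_t\nu=\nabla F$, we compute in a principal frame
$$\frac{\partial_tw}{\alpha F}=-\frac1\alpha\langle\bar\nabla_\nu Z,\nu\rangle+\sum_{k,l}b_k\nabla_lh_{kk}Z_l,$$
$$\nabla_k\nabla_kw=\langle\bar\nabla^2_{kk}Z,\nu\rangle-\kappa_k\langle\bar\nabla_\nu Z,\nu\rangle+2\kappa_k\langle\bar\nabla_kZ,e_k\rangle+\sum_l\nabla_kh_{kl}Z_l-\kappa_k^2w.$$
In $\mathcal Lw$ the derivatives of h combine to $\sum b_k\Xi_{lkk}Z_l$, which is bounded. This proves (3.1).

Let Q = F/(w−δ). At a maximum of Q on $M\times[t_1,t_2]$ occurring after time $t_1$, the gradient terms from (2.1) cancel. Since w is bounded,
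$$0\le\mathcal L\log Q\le H+C-\frac{Hw-C}{w-\delta}\le\frac{C'-\delta H}{w-\delta}.$$
So $F\le(H/n)^{n\alpha}\le C\delta^{-n\alpha}$ at that point, and $Q\le C\delta^{-\mu}$. At time $t_1$ we have Q ≤ C/δ. ∎

We also need the following standard regularity statement. Since $K^\alpha$ need not be concave in h, we recall the argument; compare [A04].

**Lemma 3.3.** *Suppose that a solution of (1.1) satisfies $\Lambda^{-1}\le\kappa_i\le\Lambda$ on $[t_0-\delta,t_0]$. Then all derivatives of h at time $t_0$ are bounded in terms of n, α, Λ, δ and smooth bounds for the ambient metric in charts of a fixed size.*

*Proof.* The curvature and speed are bounded. So on parabolic cylinders of uniform size the solution is a graph f(y,t), with bounded $f_t$, Df and $D^2f$. It solves
$$f_t=a(y,f,Df)\det\big(D^2f+A(y,f,Df)\big)^\alpha,$$
where a > 0 and A are smooth, and the eigenvalues of $D^2f+A$ lie in a compact subset of (0,∞).

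The functions $f_t$ and $\partial_kf$ solve linear uniformly parabolic equations with bounded coefficients and bounded right-hand sides. By the Krylov–Safonov estimate [KS] they are uniformly Hölder continuous.

At each fixed time, $\log\det(D^2f+A)=\alpha^{-1}\log(f_t/a)$ is then a concave uniformly elliptic equation with Hölder dependence on y. By [CC, Theorems 6.6 and 8.1], f(·,t) is bounded in $C^{2,\beta}$ for some β > 0. Interpolation with the bound on $f_t$ shows that $D^2f$ is also Hölder continuous in time. Parabolic Schauder estimates give the higher derivatives. ∎

**Proof that (1) implies (2).** Suppose that $\Omega_T$ is not a point. Being connected, it has no isolated points. By Lemma 3.1, each $\Omega_T\cap U_q$ contains a Euclidean ball, with centre $z_q$ say.

The tangent hyperplanes of $M_t\cap U_q$ support the convex set $\Omega_t\cap U_q$, which contains this ball. So the field $Z_q=x-z_q$ satisfies $\langle Z_q,\nu\rangle\ge c_q>0$ on $M_t\cap U_q$, for all t.

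Cover $\Omega_T$ by finitely many $U_q$ and combine the $Z_q$ with a partition of unity. We obtain a field Z with $\langle Z,\nu\rangle\ge c>0$ on $M_t$ for all t near T.

By Lemma 3.2, K is bounded above. Together with $\kappa_1\ge c_0$, this bounds all principal curvatures. By Lemma 3.3, X(·,t) converges smoothly to a strictly convex immersion as t → T. The flow can then be continued past T, which is a contradiction.

**Proof that (2) implies (1).** Define f = T−t on $M_t$, and f(p) = 0. This function is continuous. Away from p it is smooth, has no critical points, and has strictly convex level sets.

Choose ε > 0 and $\psi\in C^\infty(\Omega)$ such that ψ is strictly convex on {f ≤ 2ε}. For example, take $\psi=\operatorname{dist}(p,\cdot)^2$ near p. For large λ, the Hessian
$$\bar\nabla^2e^{\lambda f}=\lambda e^{\lambda f}(\bar\nabla^2f+\lambda\,df\otimes df)$$
is positive definite on the compact set {f ≥ ε}.

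Let χ be smooth and convex, with χ = 0 on $(-\infty,e^{\lambda\varepsilon}]$ and χ′ > 0 elsewhere. Then $\chi(e^{\lambda f})$ is smooth and convex on Ω, and strictly convex on {f ≥ 2ε}. So $\psi+A\chi(e^{\lambda f})$ is strictly convex on Ω for large A. ∎

## 4. The entropy near the extinction point

From now on we assume the hypotheses of Theorem B. We take t close to T and work in normal coordinates centred at p.

By Lemma 3.1, $\Omega_t$ is a Euclidean convex body, and it contains 0 in its interior. Let u(ξ,t) be its support function and d(t) its diameter. Let B be the Euclidean unit ball, and put
$$R(t)=(|\Omega_t|/|B|)^{1/(n+1)},$$
using Euclidean volume. Lemma 3.1 gives $cd^2\le R$.

Denote Euclidean quantities by hats. The two unit conormals differ by a factor $\omega=1+O(d^2)$, and the Christoffel symbols are O(d). Hence $\omega\hat h=h+O(d)$. Since $\kappa_1\ge c_0$, this additive error is also a small relative error:
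$$(1-Cd)\,h\le\hat h\le(1+Cd)\,h. \tag{4.1}$$
In particular, $M_t$ is strictly convex in the Euclidean sense. Its Euclidean normal speed is F/ω. Therefore
$$\partial_tu=-\theta\hat K^\alpha,\qquad|\log\theta(\xi,t)|\le\varepsilon(t):=C_0R(t)^{1/2}. \tag{4.2}$$
The function ε(t) decreases to 0.

For a convex body D and an interior point z, let $u_z$ be the support function of D−z. The entropy of [AGN] is
$$\mathcal E(D,z)=\frac\alpha{\alpha-1}\log\Big(\frac1{|\mathbb S^n|}\int_{\mathbb S^n}u_z^{1-1/\alpha}\Big),\qquad\mathcal E(D)=\sup_z\mathcal E(D,z).$$
For α = 1, $\mathcal E(D,z)$ is the mean of $\log u_z$. We use two facts about bodies with |D| = |B|.

**(F1)** [AGN, Proposition 2.7] If α > 1/(n+2), an upper bound for $\mathcal E(D)$ gives an upper bound for diam D.

**(F2)** [AGN, Lemmas 2.5, 4.2, 4.4] For every α > 0, the supremum is attained at an interior point. For every Λ there is δ > 0 such that, if diam D ≤ Λ and $\mathcal E(D,z)\ge\mathcal E(D)-\delta$, then $z+\delta B\subset D$.

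Define the scale-invariant quantities
$$J(t,z)=\mathcal E(\Omega_t,z)-\log R(t),\qquad J(t)=\sup_zJ(t,z).$$

**Lemma 4.1.** *The function J(t,z)+4ε(t) is nonincreasing as long as z is interior to $\Omega_t$. Consequently J(t)+4ε(t) is nonincreasing.*

*Proof.* Put $f=\hat K^\alpha/u_z$ and $d\sigma=(u_z/\hat K)\,d\xi$. Then $\int d\sigma=(n+1)|\Omega_t|$, and (4.2) gives
$$\frac d{dt}\mathcal E(\Omega_t,z)=-\frac{\int\theta f^{1+1/\alpha}d\sigma}{\int f^{1/\alpha}d\sigma},\qquad\frac{R'}R=-\frac{\int\theta f\,d\sigma}{\int d\sigma}. \tag{4.3}$$
Hölder's inequality gives
$$\int f^{1+1/\alpha}d\sigma\int d\sigma\ \ge\ \int f^{1/\alpha}d\sigma\int f\,d\sigma, \tag{4.4}$$
with equality only for constant f. Thus $\frac d{dt}\mathcal E(\Omega_t,z)\le e^{-2\varepsilon}R'/R$. Since R′ < 0, we obtain
$$\partial_tJ(t,z)\le-2\varepsilon R'/R=-4\varepsilon'.$$
The second assertion follows because the bodies are nested. ∎

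For α > 1/(n+2), Lemma 4.1 and (F1) give
$$d(t)\le CR(t). \tag{4.5}$$

## 5. The critical exponent

In this section α = 1/(n+2). The entropy is now invariant under volume-preserving affine maps, so it cannot give (4.5). We prove the following instead.

**Proposition 5.1.** *Up to translations, $\Omega_t/R(t)$ converges in the Hausdorff metric to an ellipsoid. In particular (4.5) holds.*

Let $\Phi_\tau D$ denote the exact Euclidean flow of a smooth strictly convex body D. It preserves inclusions. We use two results of Andrews.

**(F3)** [A96] If A is an affine map with $|\det A|=\lambda^{n+1}$, then $A\Phi_\tau D=\Phi_{\lambda^\mu\tau}AD$. After rescaling about its final point, $\Phi_\tau D$ converges to an ellipsoid.

**(F4)** [A96, A00] Suppose that $\delta B\subset\Phi_\tau D\subset\delta^{-1}B$ for $0\le\tau\le\tau_1$, and let $0<\tau_0\le\tau_1$. On $[\tau_0,\tau_1]$ the principal curvatures have positive upper and lower bounds, and each derivative of the support function is bounded. These bounds depend only on n, δ, $\tau_0$, $\tau_1$ and the order of the derivative.

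By (4.2) and the comparison principle, with ε = ε(t),
$$\Phi_{e^{\varepsilon}\tau}\Omega_t\subset\Omega_{t+\tau}\subset\Phi_{e^{-\varepsilon}\tau}\Omega_t \tag{5.1}$$
as long as the flow on the left exists. In particular t+τ < T for such τ.

The linearization of the rescaled Euclidean flow at the unit sphere is
$$L=\alpha\Delta_{\mathbb S^n}+\mu. \tag{5.2}$$
Its eigenvalue on spherical harmonics of degree l is $\mu-\alpha l(l+n-1)$. For the present α and l ≥ 3, this is less than −1.

Call D *η-round* if $e^{-\eta}B\subset D\subset e^\eta B$.

**Lemma 5.2.** *There are constants $r_*\le e^{-2}$, $\bar\eta>0$ and $C_*\ge1$, depending only on n, with the following property. Put $\tau_*=(1-r_*^\mu)/\mu$, and let $0<\eta,\varepsilon\le\bar\eta$. If D is η-round, its flow exists up to time $e^\varepsilon\tau_*$. If in addition D′ is a convex body with*
$$\Phi_{e^\varepsilon\tau_*}D\subset D'\subset\Phi_{e^{-\varepsilon}\tau_*}D,$$
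*then $G(D'/r_*)$ is $(\eta/2+C_*\varepsilon)$-round for some affine map G with $|G-\mathrm{id}|\le C_*\eta$.*

*Proof.* Define s by $e^{-s}=(1-\mu\tau)^{1/\mu}$, and write the support function of $\Phi_\tau D$ as $e^{-s}(1+v)$. Then
$$\partial_sv=1+v-\det\big(\nabla^2v+(1+v)I\big)^{-\alpha}.$$
Let S ≥ 2, to be chosen below, and take $\bar\eta$ small depending on S.

Comparison with balls shows that the solution exists on [0,S+1] and satisfies $|v|\le C_ne^{\mu s}\eta$. By (F4) and interpolation, $\|v\|_{C^2}\le C(S)\eta^{3/4}$ on [1,S+1]. On that interval we therefore have $|\partial_sv-Lv|\le C(S)\eta^{3/2}$. Hence
$$\|v(S)-e^{(S-1)L}v(1)\|_{C^0}\le C(S)\eta^{3/2}.$$

The part of $e^{(S-1)L}v(1)$ of degree at least 3 has supremum norm at most $C_ne^{-S}\eta$. Fix S so that this is at most η/4, and put $r_*=e^{-S}$.

The part of degree at most 2 has the form $Q\xi\cdot\xi+z\cdot\xi$, where Q is symmetric and $|Q|+|z|\le C\eta$. The ellipsoid $E=z+(I+Q)B$ has support function
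$$1+Q\xi\cdot\xi+z\cdot\xi+O(\eta^2).$$
For small $\bar\eta$, the Hausdorff distance from $r_*^{-1}\Phi_{\tau_*}D$ to E is thus at most η/3. By the speed bound in (F4), the distance from $D'/r_*$ to E is at most η/3+Cε. The map $G(x)=(I+Q)^{-1}(x-z)$ has the required properties. ∎

*Proof of Proposition 5.1.* We first show that there are times arbitrarily close to T at which $\Omega_t$ has an $\bar\eta$-round affine image.

Let $t_i\to T$. By John's theorem there are affine maps $A_i$ with $B\subset D_i:=A_i\Omega_{t_i}\subset(n+1)B$. Put $\tau_0=1/(2\mu)$. By (F4), a subsequence of $\Phi_{\tau_0}D_i$ converges to a smooth strictly convex body $D_\infty$. By (F3), some $\Phi_{\tau_1}D_\infty$ has an $\bar\eta/2$-round affine image.

Comparison with dilates of $D_\infty$ shows that $\Phi_{\sigma_i}D_i\to\Phi_{\tau_1}D_\infty$ whenever $\sigma_i\to\tau_0+\tau_1$. Since $\varepsilon(t_i)\to0$, (5.1) and (F3) give times $t_i'\in(t_i,T)$ with $A_i\Omega_{t_i'}\to\Phi_{\tau_1}D_\infty$. This proves the claim.

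Now start afresh with a time $t_0$ and an affine map $A_0$ such that $A_0\Omega_{t_0}$ is $\bar\eta$-round and $C_*\varepsilon(t_0)\le\bar\eta/2$. Put $\eta_0=\bar\eta$. Applying (5.1), (F3) and Lemma 5.2 repeatedly, we obtain
$$t_{j+1}=t_j+|\det A_j|^{-\mu/(n+1)}\tau_*,\qquad A_{j+1}=G_j\circ(r_*^{-1}A_j),$$
such that $A_j\Omega_{t_j}$ is $\eta_j$-round, where
$$\eta_{j+1}=\tfrac12\eta_j+C_*\varepsilon(t_j)\le\bar\eta,\qquad|G_j-\mathrm{id}|\le C_*\eta_j.$$

We may assume that $\bar\eta$ was chosen so small that $C_*\bar\eta\le1/2$ and $R(t_{j+1})\le R(t_j)/2$. Then $t_j\to T$ and $\sum\varepsilon(t_j)<\infty$. Hence $\sum\eta_j<\infty$, and the linear parts of $r_*^jA_j$ converge to an invertible matrix $A_\infty$.

For $t\in[t_j,t_{j+1}]$, (5.1) shows that $A_j\Omega_t$ is within o(1) of a ball with radius in $[r_*,1]$. So, up to translations, $\Omega_t/R(t)$ converges to the multiple of $A_\infty^{-1}B$ that has volume |B|. ∎

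## 6. Smooth convergence

We return to general α ≥ 1/(n+2). Estimate (4.5) now holds in all cases.

**Lemma 6.1.** *The limit $\lim_{t\to T}J(t,0)$ exists, and $cr\le u\le Cr$.*

*Proof.* We follow the idea of [AGN, Theorem 4.1]. By (4.5) the inradius of $\Omega_t/R$ is bounded below, so J(t) is bounded below. By Lemma 4.1, J(t) has a limit $J_\infty$.

Let $z_{t'}$ maximize J(t′,·). For t < t′, Lemma 4.1 gives $J(t')\le J(t,z_{t'})+4\varepsilon(t)$. As t′ → T we have $z_{t'}\to0$, and so
$$J_\infty-4\varepsilon(t)\le J(t,0)\le J(t).$$
Thus $J(t,0)\to J_\infty$. By (F2) and (4.5), $cR\le u\le CR$ for t near T.

At a maximum of u(·,t) we have $\hat K\ge u^{-n}$, and at a minimum we have $\hat K\le u^{-n}$. By (4.2), almost everywhere,
$$(u_{\max}^\mu)'\le-c,\qquad(u_{\min}^\mu)'\ge-C.$$
Integrating up to T gives $u_{\max}\ge cr$ and $u_{\min}\le Cr$. Hence R is comparable to r. ∎

**Lemma 6.2.** *For t near T we have $c/r\le\kappa_i\le C/r$.*

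*Proof.* Fix $t_1$ near T, and let Z = x be the coordinate position field. By Lemma 6.1, $w=\langle Z,\nu\rangle$ lies between cr and Cr. Applying Lemma 3.2 on $[t_1,t]$ with δ = cr(t)/2 gives $F\le Cr^{-n\alpha}$.

For the lower bound on F we adapt a test function from [AGN, §5]:
$$\Theta=\log F+\mu\log w-\log r=\log(Fr^{n\alpha})+O(1).$$
Since $(\log r)'=-r^{-\mu}$, (2.1) and (3.1) give
$$\mathcal L\Theta\ge-\frac Cr+\frac1{\alpha Fr^\mu}.$$
At a minimum of Θ over $M\times[t_1,t_2]$ occurring after $t_1$, we therefore have $Fr^{n\alpha}\ge c$. So Θ is bounded below, and
$$cr^{-n}\le K\le Cr^{-n}. \tag{6.1}$$

Finally, consider a minimum of $\log\kappa_1+\log r$ over $M\times[t_1,t_2]$ occurring after $t_1$. Use Lemma 2.1 with m = 1. Its error term is bounded, by Proposition 2.3. So at that point
$$0\ge\kappa_n-\kappa_1-C-\frac1{\alpha Fr^\mu}\ge\kappa_n-\frac Cr,$$
where we used $\kappa_1\le K^{1/n}$ and (6.1). It follows that $\kappa_1\ge K\kappa_n^{1-n}\ge c/r$ at that point.

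Thus $r\kappa_1$ has a uniform positive lower bound. The upper bound for $r\kappa_n$ then follows from (6.1). ∎

To identify the limit we use the classification of self-similar solutions.

**(F5)** [BCD]; [A03] for n = 1. Let α > 1/(n+2). A smooth closed strictly convex Euclidean hypersurface on which $\hat K^\alpha/u$ is a positive constant is a sphere centred at the origin.

For $t_0$ near T, dilate space by $1/r(t_0)$ and time by $r(t_0)^{-\mu}$. The dilated ambient metrics converge smoothly on bounded sets to the Euclidean metric as $t_0\to T$. So Lemmas 6.2 and 3.3 apply with uniform constants.

Together with (4.1), they show that U = u/r is bounded in every $C^k(\mathbb S^n)$ and that $\nabla^2U+UI\ge cI$. In the time variable s = −log r, (4.2) becomes
$$\partial_sU=U-\theta\det(\nabla^2U+UI)^{-\alpha},\qquad\theta\to1.$$

Let $s_j\to\infty$. A subsequence of $U(\cdot,s+s_j)$ converges in every $C^k(\mathbb S^n)$, locally uniformly in s, to a positive solution $U_\infty$ of this equation with θ = 1.

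By Lemma 6.1, the scale-invariant entropy of $U_\infty$ about the origin is constant in s. By (4.3) with θ = 1, equality holds in (4.4). Hence $\hat K^\alpha/U_\infty$ is constant on $\mathbb S^n$ at each time. There are two cases.

- If α > 1/(n+2), then (F5) shows that $U_\infty(\cdot,s)$ describes a ball centred at 0.
- If α = 1/(n+2), it describes a translate of a dilate of the ellipsoid in Proposition 5.1. On an ellipsoid, $\hat K^\alpha$ is proportional to the support function about the centre. So the centre is 0.

In both cases the limit of $\Omega_t/R(t)$ does not depend on the subsequence. Thus $\Omega_t/R(t)$ converges smoothly to a centred ellipsoid E with |E| = |B|, and E = B if α > 1/(n+2).

On E we have $\hat K^\alpha=u$. The second formula in (4.3) then gives $R^{n\alpha}R'\to-1$, and so R/r → 1. This proves Theorem B(ii) and the convergence ρ/r → 1 in Theorem B(i).

## 7. Rates and the Ricci term

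Let α > 1/(n+2), so that γ > 0. Put v = ρ/r−1 and s = −log r. We know that v → 0 in every $C^k$. The function v satisfies
$$\partial_sv=1+v-\frac{K^\alpha}{\langle\partial_\rho,\nu\rangle},$$
where the last term is computed for the radial graph of 1+v in the metric $\bar g_{ij}(rx)$.

This metric depends smoothly on r and equals $\delta_{ij}+O(r^2)$. For r = 0, the linearization of the right side at v = 0 is the operator L of (5.2). For v = 0 the graph is a rescaled geodesic sphere, which has
$$K=1-\tfrac13r^2\,\mathrm{Ric}_p(\xi,\xi)+O(r^3).$$
Taylor's theorem therefore gives
$$\partial_sv=Lv+f,\qquad f=\tfrac\alpha3e^{-2s}\,\mathrm{Ric}_p(\xi,\xi)+N,\qquad\|N\|_{C^k}\le C_k\big(\|v\|_{C^{k+2}}^2+e^{-3s}\big). \tag{7.1}$$

The eigenvalues of L in degrees 0 and 1 are μ and 1. All others are at most −γ. Since v is bounded, we may integrate the modes of degree 0 and 1 backwards from s = ∞. We integrate the other modes forwards from a time $s_0$. In any Sobolev norm on $\mathbb S^n$, defined spectrally, this gives
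$$\|v(s)\|\le e^{-\gamma(s-s_0)}\|v(s_0)\|+\int_{s_0}^se^{-\gamma(s-\sigma)}\|f(\sigma)\|\,d\sigma+\int_s^\infty e^{-(\sigma-s)}\|f(\sigma)\|\,d\sigma. \tag{7.2}$$

All derivatives of v are bounded. So interpolation gives $\|v\|_{C^k}\le C_{k,\delta}\|v\|_{L^2}^{1-\delta}$ for every δ ∈ (0,1). In particular,
$$\|f\|_{L^2}\le o(1)\|v\|_{L^2}+Ce^{-2s}.$$

Fix 0 < β < min{γ,2}, and for $S>s_0$ put
$$m_S=\sup_{s\ge s_0}e^{\beta\min\{s,S\}}\|v(s)\|_{L^2}<\infty.$$
The weight here is nondecreasing and grows at exponential rate at most β. Hence (7.2) gives
$$m_S\le C(s_0)+\delta(s_0)\Big(1+\frac1{\gamma-\beta}\Big)m_S,$$
where $\delta(s_0)\to0$ as $s_0\to\infty$. For large $s_0$ this bounds $m_S$ independently of S.

Interpolating again, we get $v=O(e^{-\beta s})$ in every $C^k$, for every β < min{γ,2}. Consequently $N=O(e^{-2\beta s}+e^{-3s})$ in every $C^k$. There are three cases.

- If γ < 2, then $f=O(e^{-\gamma's})$ for some γ′ > γ. So (7.2) gives $v=O(e^{-\gamma s})$.
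- If γ = 2, then $f=O(e^{-2s})$. So (7.2) gives $v=O(se^{-2s})$.
- If γ > 2, then $N=O(e^{-3s})$, and we argue as follows.

The function $\mathrm{Ric}_p(\xi,\xi)$ is the sum of the degree-two harmonic $\mathrm{Ric}_p^\circ(\xi,\xi)$ and the constant $\mathrm{Scal}(p)/(n+1)$. Hence
$$q=\frac\alpha3\left(\frac{\mathrm{Ric}^\circ_p(\xi,\xi)}{\gamma-2}-\frac{\mathrm{Scal}(p)}{(n+1)(\mu+2)}\right)$$
solves $-(L+2)q=\frac\alpha3\mathrm{Ric}_p(\xi,\xi)$. By (7.1), the function $\tilde v=v-e^{-2s}q$ satisfies $\partial_s\tilde v=L\tilde v+N$. Applying (7.2) to $\tilde v$, with N in place of f, gives $\tilde v=o(e^{-2s})$ in every Sobolev norm. This is (1.2), and the proof of Theorem B is complete. ∎
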